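\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmi}{Theorem}
\renewcommand{\thethmi}{\Alph{thmi}}
\newtheorem{cori}[thmi]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{openQ}{Question}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}

\title{A local-to-global theorem for hyperbolic geodesics in manifolds without conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that in every closed Riemannian manifold without conjugate points, the stable manifold of a hyperbolic geodesic is an entire horosphere. This holds for all geodesics in a compact hyperbolic set and for almost all geodesics of a hyperbolic measure. No assumption on the large scale geometry of the universal cover is needed. We deduce that geodesic rays diverge from these geodesics, and that one hyperbolic closed geodesic forces the fundamental group to grow at least like $\exp(R^\alpha)$. If geodesic rays diverge uniformly, one such geodesic produces a free subgroup of rank $2$. This removes the quasi-convexity hypothesis from the positive entropy theorem of Potrie and Ruggiero.
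\end{abstract}

\maketitle

\section{Introduction}

Hyperbolicity of a geodesic is an infinitesimal condition, and the stable manifold theorem turns it into information about a thin tube around the geodesic. We prove that in the absence of conjugate points this information propagates from the tube to the whole universal cover. The mechanism is an elementary superadditivity inequality, which takes over the role played by convexity in non-positive curvature.

Throughout, $M$ is a closed, connected, smooth Riemannian manifold without conjugate points of dimension $n\geq 2$, $X$ is its universal cover, and $\Gamma=\pi_1(M)$.

\subsection{Stable manifolds and horospheres}

A geodesic $c\colon\R\to X$ has two Busemann functions
\[ b^{\pm}(x)=\lim_{t\to\infty}\bigl(d(x,c(\pm t))-t\bigr). \]
Their level sets are the \emph{horospheres} of $c$. The integral curves of $-\nabla b^+$ are geodesics, called the \emph{Busemann asymptotes} of $c$, and exactly one starts at each point of $X$. A ray can thus be asymptotic to $c$ in three senses: it can stay near $c$, it can be a Busemann asymptote, or it can converge to $c$.

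Comparing these notions is a basic problem in the theory of manifolds without conjugate points. Green proved for surfaces that distinct rays from one point diverge \cite{Green}, and the corresponding question in higher dimensions is recorded by Burns and Matveev \cite[Section 7]{BM}. Pesin related horospheres to stable manifolds under an additional hypothesis, his axiom of asymptoticity \cite{Pesin}. Rifford and Ruggiero \cite{RR} and Potrie and Ruggiero \cite{PR} assume instead that $X$ is \emph{quasi-convex}, meaning that geodesics with nearby endpoints stay uniformly close, and that geodesic rays diverge uniformly. Under these hypotheses the Busemann asymptotes are exactly the rays at bounded distance \cite[Section 2]{PR}. Without them, the best statement we know of is that the stable manifold of a vector in a hyperbolic set is an open subset of its horospherical leaf \cite[Section 3]{PR}. One cannot reduce to non-positive curvature, since a closed manifold without conjugate points need not carry any non-positively curved metric \cite{OAI}.

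We settle the problem for hyperbolic geodesics. Call a geodesic of $X$ \emph{uniformly hyperbolic} if it lifts an orbit in a compact hyperbolic invariant set of the geodesic flow on $SM$. An invariant probability measure is \emph{hyperbolic} if its Lyapunov exponents transverse to the flow are non-zero almost everywhere.

\begin{thmi}[The three notions of asymptote agree]\label{thm:A}
Let $c$ be a uniformly hyperbolic geodesic, or a lift of the orbit of $\mu$--almost any vector for a hyperbolic measure $\mu$. The following are equivalent for a geodesic ray $\sigma$ in $X$.
\begin{enumerate}
\item $\liminf_{t\to\infty}d(\sigma(t),c(t))<\infty$.
\item $\sigma$ is a Busemann asymptote of $c$.
\item $d(\sigma(t),c(t+a))\to0$ exponentially fast, where $a=-b^+(\sigma(0))$.
\end{enumerate}
\end{thmi}

\begin{cori}[Stable manifolds are horospheres]\label{cor:B}
Let $c$ be as in Theorem \ref{thm:A}.
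\begin{enumerate}
\item The strong stable manifold of $c'(0)$ in $SX$ is $\{-\nabla b^+(x): b^+(x)=0\}$.
\item The two horospheres of $c$ through $c(0)$ meet only at $c(0)$.
\item If $\sigma$ is a Busemann asymptote of $c$ and $\tau\neq\sigma$ is a ray with $\tau(0)=\sigma(0)$, then $d(\sigma(t),\tau(t))\to\infty$.
\end{enumerate}
\end{cori}

For uniformly hyperbolic geodesics, the attraction takes effect in linear time.

\begin{thmi}[Linear stability]\label{thm:C}
For each compact hyperbolic invariant set there is $C>0$ so that the following hold for every geodesic $c$ lifting one of its orbits.
\begin{enumerate}
\item If $d(x,c(s))\leq R$ and $d(y,c(t))\leq R$, then the geodesic from $x$ to $y$ passes within $C$ of $c(u)$ whenever $s+C(R+1)\leq u\leq t-C(R+1)$.
\item $d(x,c)\leq C\bigl(b^+(x)+b^-(x)+1\bigr)$ for all $x\in X$.
\end{enumerate}
\end{thmi}

\subsection{Consequences for the fundamental group}

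By a theorem of Freire and Ma\~n\'e, the geodesic flow of $M$ has positive topological entropy exactly when $\Gamma$ has exponential growth \cite{FM}. At the other extreme, polynomial growth forces $M$ to be flat, by Lebedeva's extension \cite{Leb} of the theorem of Burago and Ivanov \cite{BI}. In particular, a hyperbolic closed geodesic rules out polynomial growth. Theorem \ref{thm:C} gives a much stronger bound.

\begin{thmi}[Growth]\label{thm:D}
If $M$ has a hyperbolic closed geodesic and $o\in X$, then there is $\alpha>0$ so that $\#\{g\in\Gamma: d(o,go)\leq R\}\geq\exp(R^\alpha)$ for all large $R$.
\end{thmi}

Geodesic rays \emph{diverge uniformly} in $X$ if for all $\theta,R>0$ there is $T$ so that any two rays leaving a point at angle at least $\theta$ are at least $R$ apart at all times $t\geq T$. Potrie and Ruggiero proved that a hyperbolic closed geodesic forces positive entropy if rays diverge uniformly and $X$ is quasi-convex \cite[Theorem 1.2]{PR}. We drop the second hypothesis and obtain a free subgroup.

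\begin{thmi}[Free subgroups]\label{thm:E}
If $M$ has a hyperbolic closed geodesic and geodesic rays diverge uniformly in $X$, then $\Gamma$ contains a free subgroup of rank $2$. In particular, the geodesic flow has positive topological entropy.
\end{thmi}

\subsection{Outline of the paper}

Section \ref{sec:background} isolates the local feature of a hyperbolic geodesic that we use, called a neck, and builds from necks a sequence of balls called gates. Section \ref{sec:global} proves the local-to-global inequality and derives its consequences for geodesics with necks. Section \ref{sec:necks} shows that hyperbolic geodesics have necks, which completes the proofs.

\subsection{Open questions and further directions}

Our results fall short of deciding whether every non-flat $M$ has positive entropy. Even the following case is left open, since Theorem \ref{thm:D} does not reach $\alpha=1$.

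\begin{openQ}
Does Theorem \ref{thm:E} hold without uniform divergence of rays?
\end{openQ}

\begin{openQ}
Is every uniformly hyperbolic geodesic in $X$ a Morse geodesic?
\end{openQ}

\section{Background and preliminaries}\label{sec:background}

\subsection{Busemann functions}

All geodesics have unit speed and all balls are closed. Each exponential map of $X$ is a diffeomorphism. Hence any two points are joined by a unique geodesic $[x,y]$, every geodesic is minimizing, and $d_x=d(x,\cdot)$ is smooth away from $x$. We use the following standard facts.

\begin{thm}[{\cite{Esch,Pesin,Knieper}; see also \cite[Section 2]{PR}}]\label{thm:busemann}
Every Busemann function on $X$ is $C^1$ with unit gradient, and its gradient is Lipschitz with a constant depending only on $M$. The Busemann asymptote of $c$ from $x$ is the unique ray $\sigma$ from $x$ with $b^+(\sigma(s))=b^+(x)-s$ for all $s\geq 0$. It is the limit of the segments $[x,c(t)]$ as $t\to\infty$.
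\end{thm}

Fix a geodesic $c$. Let $\sigma_x^\pm$ be the integral curve of $-\nabla b^\pm$ starting at $x$. For all $x\in X$ and $t\in\R$,
\begin{equation}\label{eq:basic}
b^+(x)\leq d(x,c(t))-t,\qquad b^-(x)\leq d(x,c(t))+t,\qquad b^\pm(c(t))=\mp t.
\end{equation}
Define
\[ h=b^++b^-,\qquad \psi_t=\max\{b^--t,\ b^++t\}. \]
The function $h$ is an analogue of Mather's barrier function \cite{Mather}. It is non-negative and vanishes on $c$. Fix $K$, depending only on $M$, so that $\nabla h$ is $K$--Lipschitz. As $h\geq0$, Taylor's formula gives $|\nabla h|^2\leq2Kh$. The function $\psi_t$ is $1$--Lipschitz and satisfies $h\leq2\psi_t$ and $|b^--t|\leq\psi_t$.

\begin{lem}\label{lem:converge}
If $\sigma$ is a ray and $d(\sigma(s_k),c(u_k))\to0$ for some $s_k,u_k\to\infty$, then $\sigma$ is a Busemann asymptote of $c$ and $b^+(\sigma(0))=\lim(s_k-u_k)$.
\end{lem}

\begin{proof}
We have $b^+(\sigma(0))=\lim\bigl(d(\sigma(0),c(u_k))-u_k\bigr)=\lim(s_k-u_k)=\lim\bigl(s_k+b^+(\sigma(s_k))\bigr)$. So the non-decreasing function $s\mapsto s+b^+(\sigma(s))$ is constant.
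\end{proof}

\subsection{Necks}

\begin{defn}[Neck]
For $r>0$, the geodesic $c$ has an \emph{$r$--neck at time $t$} if every $x\in B(c(t),r)$ satisfies the following.
\begin{itemize}
\item[(N1)] $|\nabla h(x)|\geq r\cdot d(x,c)$.
\item[(N2)] For all $s\geq0$, both $d\bigl(\sigma_x^+(s),c(s-b^+(x))\bigr)$ and $d\bigl(\sigma_x^-(s),c(b^-(x)-s)\bigr)$ are at most $e^{-rs}/r$.
\end{itemize}
We say $c$ has \emph{recurrent necks} if, for some $r$, it has $r$--necks at arbitrarily large times. It has \emph{uniform necks} if, for some $r$, it has an $r$--neck at every time.
\end{defn}

An $r$--neck is also an $r'$--neck for every $r'<r$. The next two lemmas are the consequences of (N1) that we need.

\begin{lem}\label{lem:barrier}
For each $r>0$ there is $\kappa(r)\in(0,r)$ so that if $c$ has an $r$--neck at time $t$, then $\psi_t\geq\kappa(r)$ on $\partial B(c(t),r)$.
\end{lem}

\begin{proof}
Let $d(x,c(t))=r$, let $\psi=\psi_t(x)$, and let $c(s)$ be a point of $c$ closest to $x$. By (N1), $d(x,c(s))\leq\sqrt{2Kh(x)}/r\leq2\sqrt{K\psi}/r$. Also $|s-t|\leq d(x,c(s))+|b^-(x)-t|$. Therefore $r\leq\psi+4\sqrt{K\psi}/r$, which bounds $\psi$ from below.
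\end{proof}

\begin{lem}\label{lem:approach}
For all $r,R,\delta>0$ there is $N$ so that the following holds. Let $\sigma$ be a geodesic from $B(c(t),R)$ to $B(c(t'),R)$, where $t<t'$. Suppose $c$ has $r$--necks at times $u_1,\dots,u_N$ that are pairwise at least $2r+1$ apart, and $\sigma$ contains a point $q_l$ of each $B(c(u_l),r)$. Then $d(q_l,c)<\delta$ for some $l$.
\end{lem}

\begin{proof}
Along $\sigma$ we have
\[ |\nabla h|^2\leq2|\nabla b^++\sigma'|^2+2|\nabla b^--\sigma'|^2=8+4\bigl((b^+-b^-)\circ\sigma\bigr)'. \]
The length of $\sigma$ is at most $t'-t+2R$, and $b^+-b^-$ decreases by at least $2(t'-t)-4R$ along it. Hence $\int_\sigma|\nabla h|^2\leq32R$.

If $d(q_l,c)\geq\delta$ for all $l$, then $|\nabla h(q_l)|\geq r\delta$ by (N1). The $q_l$ are pairwise at least $1$ apart and $|\nabla h|$ is $K$--Lipschitz. So the integral is at least $(N-1)(r\delta/2)^2\min\{1,r\delta/2K\}$, which is impossible for large $N$.
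\end{proof}

\subsection{Gates}

\begin{defn}[Before and after]\label{defn:before}
Let $B$ be a ball centered at $p=c(t)$ and let $\epsilon\geq0$. A point $x$ is \emph{$\epsilon$--before} $B$ if $d_x-b^-\geq d_x(p)-t-\epsilon$ on $B$. A point $y$ is \emph{$\epsilon$--after} $B$ if $d_y-b^+\geq d_y(p)+t-\epsilon$ on $B$.
\end{defn}

By \eqref{eq:basic}, the point $c(s)$ is $0$--before $B$ if $s\leq t$ and $0$--after $B$ if $s\geq t$.

Definition \ref{defn:before} involves only the restrictions of $d_x$ and $d_y$ to $B$. The next lemma draws a global conclusion from it. The idea of deducing connectedness of sublevel sets from a lack of critical points was used for displacement functions by Croke and Schroeder \cite{CS} and by Ivanov and Kapovitch \cite{IK}.

\begin{lem}[Gate lemma]\label{lem:gate}
Let $B$ be a ball centered at $p=c(t)$ with $\psi_t\geq\kappa$ on $\partial B$, and let $0\leq\epsilon<\kappa/2$. If $x$ is $\epsilon$--before $B$ and $y$ is $\epsilon$--after $B$, then every path from $x$ to $y$ of length less than $d(x,p)+d(p,y)+\kappa-\epsilon$ meets $B$. In particular, $[x,y]$ meets $B$.
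\end{lem}

\begin{proof}
We can assume $x,y\notin B$. Let $S$ be the sphere centered at $x$ through $p$, which is a compact smooth hypersurface. Let $f=d_y|_S$, let $U=\{f<f(p)+\kappa-\epsilon\}$, and let $W$ be the component of $U$ containing $p$. For $w\in S\cap B$, the hypotheses give
\begin{equation}\label{eq:onS}
b^-(w)-t\leq\epsilon,\qquad b^+(w)+t\leq f(w)-f(p)+\epsilon.
\end{equation}
Thus $\psi_t<\kappa$ on $U\cap B$. So $U$ misses $\partial B$, and $W\subseteq B$.

On each component of $U$ the function $f$ attains its minimum, because the component is open in $S$ and $f=f(p)+\kappa-\epsilon$ on its frontier. Let $q$ minimize $f$ on $W$. Since $q\neq y$, the first variation gives $\nabla d_y(q)=\pm\nabla d_x(q)$.

Suppose the sign is $+$, so that $[q,x]$ and $[q,y]$ leave $q$ in the same direction. By \eqref{eq:onS}, $\psi_t(q)\leq\epsilon$, so $B$ contains the ball of radius $\kappa-\epsilon$ about $q$. Both segments therefore contain a point $q'\in B$ at distance $\kappa-\epsilon$ from $q$, and
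\[ d_x(q')+d_y(q')\leq d_x(p)+d_y(p)-2(\kappa-\epsilon). \]
Adding the two hypotheses at $q'$ gives $d_x(q')+d_y(q')\geq d_x(p)+d_y(p)+h(q')-2\epsilon$. Since $h\geq0$, we get $\kappa\leq2\epsilon$, a contradiction.

So the sign is $-$, and $[x,q]\cup[q,y]$ is a geodesic. It is minimizing, so $y$ lies strictly outside $S$ and $f$ is smooth. Each critical point of $f$ lies on the complete geodesic through $x$ and $y$. Hence there are only two: $q$, and a point where $f$ takes the largest possible value $d(x,y)+d(x,p)$. On a component of $U$ other than $W$, the minimum of $f$ would be attained at this second point. Then $f$ would be constant on that component and have infinitely many critical points. So $U=W\subseteq B$.

Finally, a path as in the statement crosses $S$, and its length bound forces the crossing point into $U$.
\end{proof}

\begin{prop}[Existence of gates]\label{prop:gates}
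Suppose $c$ has $r$--necks at arbitrarily large times. Set $\rho=\kappa(r)/5$ and $\eta=\kappa(\rho)/7$. There are $r$--neck times $t_0<t_1<\cdots$, pairwise at least $2r+1$ apart, so that the balls $B_j=B(c(t_j),\rho)$ satisfy the following.
\begin{itemize}
\item[(G1)] $\psi_{t_j}\geq7\eta$ on $\partial B_j$.
\item[(G2)] $|d(w,w')-b^+(w)-b^-(w')|\leq\eta$ whenever $w\in B_i$, $w'\in B_j$ and $i<j$.
\end{itemize}
If $c$ has an $r$--neck at every time, we can take $t_j=jL$ for all $j\in\Z$, where $L$ is any number exceeding a constant that depends only on $r$ and $K$.
\end{prop}

\begin{proof}
Let $N$ be given by Lemma \ref{lem:approach} with $R=\rho$ and $\delta=\eta/2$. Let $D\geq2r+1$ satisfy $2e^{-r(D/2-r)}/r\leq\eta$. Choose an increasing sequence of $r$--neck times with gaps at least $D$, and let the $t_j$ be every $(N+1)$st term. If every time is an $r$--neck time, use all multiples of $D$. Property (G1) is Lemma \ref{lem:barrier} for $\rho$--necks.

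For the upper bound in (G2), let $u=(t_i+t_j)/2$. The numbers $s=u+b^+(w)$ and $s'=b^-(w')-u$ are at least $D/2-r$. By (N2),
\[ d(w,w')\leq d(w,c(u))+d(c(u),w')\leq s+s'+\eta=b^+(w)+b^-(w')+\eta. \]

For the lower bound, the broken geodesic through $c(t_i),w,w',c(t_j)$ has length at most $t_j-t_i+4\rho<t_j-t_i+\kappa(r)$. By Lemma \ref{lem:barrier} and Lemma \ref{lem:gate} with $\epsilon=0$, it meets the $r$--ball at each of the chosen neck times strictly between $t_i$ and $t_j$. There are at least $N$ of these balls, and they miss $B_i\cup B_j$. So $[w,w']$ meets all of them. By Lemma \ref{lem:approach}, it passes within $\eta/2$ of some $c(v)$. Now \eqref{eq:basic} gives
\[ d(w,w')\geq d(w,c(v))+d(c(v),w')-\eta\geq b^+(w)+b^-(w')-\eta.\qedhere \]
\end{proof}

\section{The local-to-global inequality and its consequences}\label{sec:global}

In this section $c$ has recurrent necks. We fix $\rho$, $\eta$, $t_j$ and $B_j$ as in Proposition \ref{prop:gates}, write $p_j=c(t_j)$, and call the $B_j$ \emph{gates}. When $c$ has uniform necks, we take $t_j=jL$ for $j\in\Z$. Define the $1$--Lipschitz functions
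\[ \alpha_j(z)=\min_{w\in B_j}\bigl(d(z,w)-b^-(w)\bigr),\qquad \beta_j(z)=\min_{w\in B_j}\bigl(d(z,w)-b^+(w)\bigr). \]
We say $z$ is \emph{before $j$} if it is $2\eta$--before $B_j$, and \emph{after $j$} if it is $2\eta$--after $B_j$. These are the closed conditions
\[ d(z,p_j)-t_j\leq\alpha_j(z)+2\eta\qquad\text{and}\qquad d(z,p_j)+t_j\leq\beta_j(z)+2\eta \]
respectively. Taking $w=p_j$ shows that every $z$ satisfies
\begin{equation}\label{eq:center}
\alpha_j(z)\leq d(z,p_j)-t_j,\qquad\beta_j(z)\leq d(z,p_j)+t_j.
\end{equation}

\subsection{The local-to-global inequality}

Reversing $c$ exchanges $b^+$ with $b^-$, $\alpha$ with $\beta$, and before with after. It reverses the order of the gates and preserves (G1) and (G2). So each item of the next lemma has a mirror image, which we use under the same name.

\begin{lem}\label{lem:rules}
Let $m<j$.
\begin{enumerate}
\item Each $w\in B_m$ is before $j$ and satisfies $\alpha_j(w)\leq b^+(w)+\eta$.
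\item If $x$ is before $m$ and $y$ is after $m$, then $[x,y]$ meets $B_m$ and $d(x,y)\geq\alpha_m(x)+\beta_m(y)$. Moreover, $\alpha_m(x)\leq b^+(x)$.
\item If $w'\in B_j$ realizes $\alpha_j(z)$ and $[z,w']$ meets $B_m$, then $z$ is before $j$.
\item If $z$ is before $m$, then $z$ is before $j$.
\item If $w'\in B_j$ realizes $\alpha_j(z)$ and $y\in[z,w']$, then $\alpha_j(y)=\alpha_j(z)-d(z,y)$. If $z$ is not before $j$, then neither is $y$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By (G2), the function $d_w-b^-$ is within $\eta$ of $b^+(w)$ on $B_j$.

(2) By (G1) and Lemma \ref{lem:gate}, $[x,y]$ contains some $q\in B_m$. So $d(x,y)\geq\alpha_m(x)+\beta_m(y)+h(q)$. For the last claim, take $y=c(T)$ with $T\geq t_m$, note $\beta_m(y)=T$, and let $T\to\infty$.

(3) If $q\in[z,w']\cap B_m$, two applications of (G2) give
\[ \alpha_j(z)=d(z,q)+d(q,w')-b^-(w')\geq d(z,q)+b^+(q)-\eta\geq d(z,q)+d(q,p_j)-t_j-2\eta. \]
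The right side is at least $d(z,p_j)-t_j-2\eta$.

(4) Every point of $B_j$ is after $m$ by (1), so this follows from (2) and (3).

(5) The point $w'$ shows $\alpha_j(y)\leq\alpha_j(z)-d(z,y)$, and equality holds because $\alpha_j$ is $1$--Lipschitz. Hence $d(y,p_j)-\alpha_j(y)\geq d(z,p_j)-\alpha_j(z)$.
\end{proof}

\begin{defn}[Straddling]
For $i<j$, a point $z$ \emph{straddles} $[i,j]$ if it is not after $i$ and not before $j$. The \emph{excess} of any point $z$ over $[i,j]$ is $e_{ij}(z)=\beta_i(z)+\alpha_j(z)$.
\end{defn}

By Lemma \ref{lem:rules}(4), a point that straddles $[i,j]$ straddles all of its subintervals. Our main technical result says that straddling many gates requires a large excess.

\begin{thm}[Local-to-global inequality]\label{thm:main}
If $k\geq 1$ and $z$ straddles $[i,i+2k]$, then $e_{i,i+2k}(z)\geq5\eta k$.
\end{thm}

Here is the idea. The case $k=1$ is the gate lemma. For the inductive step, cut the interval in two and slide copies of $z$ toward its two ends. Each copy loses excess over its own part of the interval, and by induction it eventually stops straddling that part. At that moment the geodesic between the copies must pass through the gate at the cut. It cannot be longer than the route back through $z$, and this makes the two lower bounds add.

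\begin{proof}
Let $j=i+2k$. Let $w\in B_i$ realize $\beta_i(z)$ and $w'\in B_j$ realize $\alpha_j(z)$.

Suppose $k=1$ and $e_{ij}(z)<5\eta$. Put $m=i+1$. By \eqref{eq:basic}, the path $[w,z]\cup[z,w']$ has length
\[ b^+(w)+b^-(w')+e_{ij}(z)<d(w,p_m)+d(p_m,w')+5\eta. \]
Since $w$ is before $m$ and $w'$ is after $m$, Lemma \ref{lem:gate} with $\kappa=7\eta$ and $\epsilon=2\eta$ shows that this path meets $B_m$. By Lemma \ref{lem:rules}(3), $z$ is after $i$ or before $j$, a contradiction.

Now let $k\geq2$, put $m=i+2$, and fix $\delta\in(0,\eta)$. As $z$ straddles $[i,m]$, we have $e_{im}(z)\geq5\eta$. On the other hand, $\beta_i(w)\leq-b^+(w)$, so $e_{im}(w)\leq\eta$ by Lemma \ref{lem:rules}(1). By continuity, there is $x\in[z,w]$ with
\[ e_{im}(x)=5\eta-\delta. \]
By the case $k=1$, the point $x$ does not straddle $[i,m]$. By Lemma \ref{lem:rules}(5), it is not after $i$. So $x$ is before $m$.

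Likewise, $e_{mj}(z)\geq5\eta(k-1)$ by induction and $e_{mj}(w')\leq\eta$. So there is $y\in[z,w']$ with
\[ e_{mj}(y)=5\eta(k-1)-\delta. \]
This point does not straddle $[m,j]$ and is not before $j$, so it is after $m$. Items (2) and (5) of Lemma \ref{lem:rules} now give
\begin{align*}
5\eta k-2\delta&=\beta_i(x)+\alpha_m(x)+\beta_m(y)+\alpha_j(y)\\
&\leq\bigl(\beta_i(z)-d(z,x)\bigr)+d(x,y)+\bigl(\alpha_j(z)-d(z,y)\bigr)\leq e_{ij}(z).
\end{align*}
Letting $\delta\to0$ finishes the proof.
\end{proof}

\begin{cor}\label{cor:before}
Every $z\in X$ is before $j$ for all large $j$. If $c$ has uniform necks, there is $C_0=C_0(\rho,\eta,L)$ so that whenever $d(z,c(s))\leq R$, the point $z$ is before every $j$ with $t_j\geq s+C_0(R+1)$ and after every $j$ with $t_j\leq s-C_0(R+1)$.
\end{cor}

\begin{proof}
Let $d(z,c(s))\leq R$ and let $i$ be the first index with $t_i>s+R+\rho$. The point $c(s)$ is before $i$ and $[c(s),z]$ misses $B_i$, so $z$ is not after $i$. By \eqref{eq:center}, $e_{ij}(z)\leq2R+2(t_i-s)$ for all $j>i$. By Theorem \ref{thm:main}, $z$ is before $i+2k$, and hence before every later index, as soon as $5\eta k>2R+2(t_i-s)$. For uniform necks, $t_i-s\leq R+\rho+L$, which gives the linear bound. The remaining statement is its mirror image.
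\end{proof}

\subsection{Asymptotic rays}

\begin{prop}\label{prop:A}
The conclusions of Theorem \ref{thm:A} and Corollary \ref{cor:B} hold for every geodesic $c$ with recurrent necks.
\end{prop}

\begin{proof}
Clearly (3) implies (1).

Assume (2). By Corollary \ref{cor:before}, $\sigma(0)$ is before some $j$. So $[\sigma(0),c(T)]$ meets $B_j$ for all $T\geq t_j$. By Theorem \ref{thm:busemann}, $\sigma$ also meets $B_j$. Applying (N2) at the intersection point gives (3).

Assume (1), and choose $R$ and $s_l\to\infty$ with $d(\sigma(s_l),c(s_l))\leq R$. We claim that for each fixed $i$, the point $z=\sigma(s_l)$ is after $i$ when $l$ is large.

Let $m=i+2k$, where $5\eta k>2R$. If $z$ were before $m$, Lemma \ref{lem:rules}(2) would give
\[ -t_m\leq d(z,p_m)-t_m\leq b^+(z)+2\eta\leq R-s_l+2\eta, \]
which fails for large $l$. So if $l$ is large and $z$ is not after $i$, then $z$ straddles $[i,m]$. Let $w\in B_i$ realize $\beta_i(z)$. Since $w$ is before $m$, there is a first point $z'\neq z$ on $[z,w]$ that is before $m$. All earlier points straddle $[i,m]$, so $e_{im}(z')\geq5\eta k$ by Theorem \ref{thm:main} and continuity. However, Lemma \ref{lem:rules}(2), Lemma \ref{lem:rules}(5) and \eqref{eq:center} give
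\[ e_{im}(z')\leq\beta_i(z')+b^+(z')\leq\beta_i(z)+b^+(z)\leq(R+s_l)+(R-s_l)=2R. \]
This contradiction proves the claim.

Since $\sigma(0)$ is before all large $i$, the claim shows that $\sigma$ meets $B_i$ for all large $i$. Apply Lemma \ref{lem:approach} to the segments $\sigma|_{[0,s_l]}$, with arbitrarily small $\delta$ and arbitrarily late gates. It produces points of $\sigma$ that approach $c$ at times tending to $+\infty$. Lemma \ref{lem:converge} now gives (2).

Item (1) of Corollary \ref{cor:B} follows from this equivalence and Lemma \ref{lem:converge}. For item (2), suppose $h(x)=0$. The function $h$ is non-increasing along $\sigma_x^+$, so $h$ and $\nabla h$ vanish on that ray. The ray meets a gate, and by (N1) it does so at a point of $c$. By uniqueness of Busemann asymptotes it is tangent to $c$ there, so $x\in c$. If also $b^+(x)=0$, then $x=c(0)$. For item (3), if $d(\sigma(t),\tau(t))\not\to\infty$, then $\tau$ satisfies condition (1) of Theorem \ref{thm:A}. It is then the Busemann asymptote from $\sigma(0)$, so $\tau=\sigma$.
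\end{proof}

\subsection{Linear stability and growth}

\begin{prop}\label{prop:C}
If $c$ has an $r$--neck at every time, then the conclusions of Theorem \ref{thm:C} hold with $C$ depending only on $r$ and $K$.
\end{prop}

\begin{proof}
By Corollary \ref{cor:before} and Lemma \ref{lem:rules}(2), the geodesic $[x,y]$ meets every $B_j$ with $s+C_0(R+1)\leq t_j\leq t-C_0(R+1)$. This proves item (1).

For item (2), Corollary \ref{cor:before} provides $i<j$ with $x$ after $i$ and before $j$. Choose such a pair with $j-i$ minimal. By Lemma \ref{lem:rules}(2),
\begin{equation}\label{eq:twosides}
\bigl(d(x,p_i)+t_i\bigr)+\bigl(d(x,p_j)-t_j\bigr)\leq h(x)+4\eta.
\end{equation}
If $j-i\geq4$, let $k=\lfloor(j-i-2)/2\rfloor$. By minimality, $x$ straddles $[i+1,i+1+2k]$. The right endpoint is $j-1$ or $j-2$, so \eqref{eq:center} and \eqref{eq:twosides} bound the excess over this interval by $h(x)+4\eta+6L$. Theorem \ref{thm:main} therefore bounds $j-i$ by a constant multiple of $h(x)+1$. Finally, \eqref{eq:twosides} gives $2d(x,c)\leq h(x)+4\eta+(j-i)L$.
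\end{proof}

For the rest of this section, $c$ has uniform necks and lifts a closed geodesic. We choose $L$ to be a multiple of its period, so that some $\gamma\in\Gamma$ satisfies $\gamma c(t)=c(t+L)$. Put $o=c(0)$, so $p_j=\gamma^jo$. Since $X$ is diffeomorphic to $\R^n$ and $n\geq2$, the group $\Gamma$ has one end. In particular, it is not virtually cyclic.

\begin{prop}\label{prop:D}
Let $V(R)=\#\{g\in\Gamma:d(o,go)\leq R\}$. There is $\alpha>0$ so that $V(R)\geq\exp(R^\alpha)$ for all large $R$.
\end{prop}

\begin{proof}
Let $R\geq1$ and $N=\lceil C_0(R+1)/L\rceil$. Suppose $g,g'\in\Gamma$ move $o$ by at most $R$, and put $f=g\gamma^{2N}g'$. Then $d(o,fo)\leq QR$ for a constant $Q>2$ independent of $R$.

By Corollary \ref{cor:before}, $g^{-1}o$ is before $N$ and $\gamma^{2N}g'o$ is after $N$. So the geodesic between them meets $B_N$. Translating by $g$, the point $g\gamma^No$ is within $\rho$ of $[o,fo]$. There are at most $AR$ such orbit points, where $A\geq1$ is a constant. Hence each $f$ arises from at most $AR$ pairs $(g,g')$, and
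\[ V(QR)\geq V(R)^2/(AR). \]
Thus $W(R)=V(R)/(AQR)$ satisfies $W(QR)\geq W(R)^2$. A group of at most linear growth is virtually cyclic \cite{Gromov}, so $W(R_0)\geq2$ for some $R_0\geq1$. It follows that $V(Q^mR_0)\geq2^{2^m}$ for all $m$. Any $\alpha<\log2/\log Q$ now works.
\end{proof}

\subsection{Free subgroups}

In this subsection we also assume that geodesic rays diverge uniformly. Consequently, for fixed $R$, the angle subtended at $q$ by two points at most $R$ apart tends to $0$, uniformly, as their distance from $q$ tends to infinity. This improves the linear bound of Theorem \ref{thm:main} to a superlinear one.

\begin{lem}\label{lem:superlinear}
For every $C>0$ and all sufficiently large $k$, any point $z$ that straddles $[i,i+4k]$ satisfies $d(z,p_i)>Ck$.
\end{lem}

\begin{proof}
Translating by a power of $\gamma$, assume $i=0$, and put $j=4k$. Suppose $d(z,p_0)\leq Ck$. Let $w'\in B_j$ realize $\alpha_j(z)$. No point of $[z,w']$ is before $j$, and this segment has length at most $(R-1)k$, where $R=C+4L+\rho+1$.

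For $m=0,2,\dots,2k$, let $y_m$ be the first point of $[z,w']$ that is after $m$. These points exist, occur in order, and differ from $z$, by items (1) and (4) of Lemma \ref{lem:rules}. So $d(y_m,y_{m+2})\leq R-1$ for some even $m\leq2k-2$. Put $y=y_{m+2}$ and choose $z'$ on the segment just before $y_m$, with $d(z',y)\leq R$. Then $z'$ straddles $[m,j]$. Since $z'$ is not before $j$, Corollary \ref{cor:before} gives
\begin{equation}\label{eq:far}
d(z',p_m)>2kL/C_0-1.
\end{equation}

Let $w\in B_m$ realize $\beta_m(z')$. As in the proof of Theorem \ref{thm:main}, there is $x\in[z',w]$ with $e_{m,m+2}(x)=4\eta$, and $x$ is before $m+2$. We have
\[ d(w,x)=b^+(w)+\beta_m(x)=b^+(w)+4\eta-\alpha_{m+2}(x)\leq4\eta+2L+2\rho. \]
Because $y$ is after $m+2$, Lemma \ref{lem:rules}(2) and (G2) give
\begin{align*}
d(w,x)+d(x,y)&\geq b^+(w)+4\eta+\beta_{m+2}(y),\\
d(w,y)\leq d(w,p_{m+2})+d(p_{m+2},y)&\leq b^+(w)+3\eta+\beta_{m+2}(y).
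\end{align*}
Thus $F=d_y-d_{z'}$ satisfies $F(x)-F(w)=d(w,x)+d(x,y)-d(w,y)\geq\eta$.

At each point of $[w,x]$, the norm of $\nabla F$ is at most the angle subtended by $y$ and $z'$. By \eqref{eq:far}, this angle tends to $0$ as $k\to\infty$. The length of $[w,x]$ is bounded independently of $k$, so we have a contradiction for large $k$.
\end{proof}

\begin{lem}\label{lem:translate}
Suppose $g\in\Gamma$ does not preserve $c(\R)$. For all large $N$, every point of $gB_N\cup gB_{-N}$ is before $N-1$ and after $-(N-1)$.
\end{lem}

\begin{proof}
By symmetry it suffices to treat ``before''. Fix a sign $s=\pm1$. We claim there is $i$ so that, for all large $N$, no point of $gB_{sN}$ is after $i$.

Suppose not, and take any $i$ large enough that $go$ is before $i$. For arbitrarily large $N$, some geodesic from $go$ to $gB_{sN}$ meets $B_i$. By uniform divergence these geodesics converge to the ray $\sigma(t)=gc(st)$. So $\sigma$ meets $B_i$ for all large $i$. By Proposition \ref{prop:A}, $d(\sigma(t),c(t+a))\to0$ for some $a$. The elements $\gamma^{-l}g\gamma^{sl}$, $l\geq0$, then move $o$ a bounded distance, so two of them coincide. This makes $t\mapsto d(gc(st),c(t+a))$ periodic, hence zero, contrary to the choice of $g$.

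With $i$ as in the claim, a point of $gB_{sN}$ that is not before $N-1$ straddles $[i,N-1]$. Its distance from $p_i$ is at most $NL+d(go,p_i)+\rho$. For large $N$ this contradicts Lemma \ref{lem:superlinear}.
\end{proof}

\begin{prop}\label{prop:E}
The group $\Gamma$ contains a free subgroup of rank $2$.
\end{prop}

\begin{proof}
This is a ping-pong argument. Since $\Gamma$ is not virtually cyclic, some $g\in\Gamma$ does not preserve $c(\R)$. Choose $N\geq2$ so that Lemma \ref{lem:translate} holds for both $g$ and $g^{-1}$, and put $a=\gamma^{2N}$. We show that $a$ and $gag^{-1}$ generate a free group. After conjugation by a power of $a$, any non-trivial reduced word in them has the form
\[ f=a^{m_1}g_1a^{m_2}\cdots g_{k-1}a^{m_k},\qquad m_l\neq0,\quad g_l=g^{\pm1}. \]
Let $f_1=1$ and $f_{l+1}=f_la^{m_l}g_l$. Let $s_l$ be the sign of $m_l$, and equip the geodesic $c_l(t)=f_lc(s_lt)$ with the gates $B^l_j=f_lB_{s_lj}$. We prove by induction that $o$ is before $B^l_N$, with respect to $c_l$. This holds for $l=1$ because $o=c_1(0)$.

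Assume it holds for some $l<k$. Consider the gates
\[ G=B^l_{2N|m_l|-N}=f_la^{m_l}B_{-s_lN},\qquad H=B^{l+1}_N=f_la^{m_l}g_lB_{s_{l+1}N}. \]
By Lemma \ref{lem:rules}(4), $o$ is before $G$ with respect to $c_l$. Lemma \ref{lem:translate} for $g_l$ shows that every point of $H$ is after $G$ with respect to $c_l$. The same lemma for $g_l^{-1}$ shows that every point of $G$ is before $B^{l+1}_{N-1}$ with respect to $c_{l+1}$. So for each $w'\in H$, the geodesic $[o,w']$ contains some $q\in G$, and $[q,w']$ meets $B^{l+1}_{N-1}$. By Lemma \ref{lem:rules}(3), $o$ is before $H$. This completes the induction.

The point $fo=c_k(2N|m_k|L)$ is after $B^k_N$ and does not lie in it. Since $[o,fo]$ meets $B^k_N$, we conclude $fo\neq o$.
\end{proof}

\section{Geodesics with necks}\label{sec:necks}

It remains to find necks. Write $\phi_t$ for the geodesic flow and $E^s,E^u$ for the stable and unstable subspaces. In the situations below, both have dimension $n-1$ because the flow is a contact flow. We use the stable manifold theorem in the following form.

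\begin{thm}[{\cite{KH} for hyperbolic sets; \cite{Ruelle,BP} for measures}]\label{thm:stable}
Let $v$ be a vector in a compact hyperbolic invariant set, or almost any vector for a hyperbolic measure. There are $C^1$ discs $W^s$ and $W^u$ through $v$, tangent to $E^s(v)$ and $E^u(v)$, and constants $A,\lambda>0$ so that
\[ d(\phi_tw,\phi_tv)\leq Ae^{-\lambda|t|} \]
for $w\in W^s$ and $t\geq0$, and for $w\in W^u$ and $t\leq0$. On a compact hyperbolic set the constants are uniform, and the discs have uniform size and depend continuously on $v$ in the $C^1$ topology.
\end{thm}

\begin{prop}\label{prop:necks}
The geodesics lifting the orbits in a compact hyperbolic invariant set have uniform necks, with a common value of $r$. For a hyperbolic measure, the lifts of almost every orbit have recurrent necks.
\end{prop}

\begin{proof}
Let $v$ be as in Theorem \ref{thm:stable}. Lift $v$ and its discs to $SX$, and let $c$ be the geodesic with $c'(0)=v$. We first find a neck at time $0$.

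After shrinking $W^s$, flowing it for small positive and negative times produces a $C^1$ submanifold $W^{cs}$ of dimension $n$. By Lemma \ref{lem:converge}, it lies in the graph of the Lipschitz vector field $-\nabla b^+$. So the projection $W^{cs}\to X$ is locally bi-Lipschitz onto its image, and its differential at $v$ is injective. By the inverse function theorem, $-\nabla b^+$ is $C^1$ near $c(0)$, and its graph there is an open subset of $W^{cs}$. In the same way, $\nabla b^-$ is $C^1$ near $c(0)$, with graph open in the submanifold $W^{cu}$ obtained from $W^u$.

The tangent spaces of $W^{cs}$ and $W^{cu}$ at $v$ meet exactly in the flow direction. Hence the derivative of $\nabla h=\nabla b^--(-\nabla b^+)$ at $c(0)$ has kernel $\R v$. Since $\nabla h$ is $C^1$ near $c(0)$ and vanishes on $c$, property (N1) holds for small $r$. Property (N2) holds for small $r$ by Theorem \ref{thm:stable}, with the time shifts identified by Lemma \ref{lem:converge}.

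On a compact hyperbolic set, the $C^1$ continuity of the discs makes the fields $\nabla b^\pm$ near $c(0)$ depend $C^1$ continuously on $v$. So $r$ can be chosen locally constant in $v$, and then constant by compactness. As the set is invariant, this gives an $r$--neck at every time.

For a hyperbolic measure, let $\mathcal N_r\subseteq SM$ be the set of vectors whose lifted geodesics have an $r$--neck at time $0$. The Busemann functions are pointwise limits of continuous functions of $(v,x)$, so they and their gradients are Borel. By continuity in $x$ and $s$, conditions (N1) and (N2) need only be checked on countable dense sets. Hence $\mathcal N_r$ is Borel. We have shown that $\bigcup_k\mathcal N_{1/k}$ has full measure. By Poincar\'e recurrence, almost every vector returns to some fixed $\mathcal N_{1/k}$ at arbitrarily large times.
\end{proof}

\begin{proof}[Proofs of the results in the introduction]
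Theorem \ref{thm:A} and Corollary \ref{cor:B} follow from Propositions \ref{prop:necks} and \ref{prop:A}, and Theorem \ref{thm:C} from Propositions \ref{prop:necks} and \ref{prop:C}. A hyperbolic closed orbit is a compact hyperbolic set, so Propositions \ref{prop:D} and \ref{prop:E} give Theorems \ref{thm:D} and \ref{thm:E}. A change of basepoint in Theorem \ref{thm:D} is absorbed by decreasing $\alpha$. The entropy statement follows from \cite{FM}, since a group with a free subgroup of rank $2$ has exponential growth.
\end{proof}

\end{document}
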